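# Coherence of the $L^p$-cohomology of the $\bar\partial$-operator on complex spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every reduced complex space of pure dimension, the obstructions to solving the $\bar\partial$-equation locally in $L^p$ form a coherent analytic sheaf. This holds in every bidegree and for every $1\le p\le\infty$. Near a given point the sheaf changes only finitely many times as $p$ varies. The singularities need not be isolated, normal or algebraic. In particular, the $L^p$-Dolbeault cohomology of a compact Hermitian space is finite dimensional, and $\bar\partial$ has closed range.

## 1. Introduction

On a complex manifold, a $\bar\partial$-closed $(k,q)$-form in $L^p$ with $q\ge1$ has local primitives in $L^p$. At a singular point this can fail, in a way that depends on $p$. Andersson, Lärkäng, Ruppenthal, Samuelsson Kalm and Wulcan [ALRSW] analysed the du Val singularities. They showed that for $p$ above a threshold less than $2$, a closed $(0,1)$-form is locally exact in $L^p$ precisely when one linear condition holds. For large $p$ the condition disappears.

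Most other results concern $p=2$. The complex of $(n,q)$-forms is then exact for $q\ge1$ at any singularity of an $n$-dimensional space [PS]. Other bidegrees have been studied mainly at isolated singularities [FOV1, OV, R2]; see [R3] for a recent account. For $p\neq2$ there are results for curves [FG], for cones [R1, LR] and for du Val singularities [AZ, ALRSW]. On general spaces one can solve the equation with a loss of powers of the distance to the singular set [FOV2], or in suitable sheaves of currents [AS].

In this paper we prove a finiteness theorem for all singularities and all exponents. Let $X$ be a reduced complex space of pure dimension $n$ with a Hermitian metric, that is, a metric on $X_{reg}$ locally induced by a smooth metric in an ambient space. Let $\mathcal L_p^{k,q}$ be the sheaf on $X$ of $(k,q)$-forms $\varphi$ on $X_{reg}$ such that $\varphi$ and $\bar\partial\varphi$ are in $L^p$ on compact subsets of $X$. Here $\bar\partial$ is taken in the sense of distributions on $X_{reg}$, which gives the weak extension $\bar\partial_w$. The strong extension $\bar\partial_s$ is the graph closure of $\bar\partial$ on smooth forms with compact support in $X_{reg}$. Let $\mathcal H_p^{k,q}$ be the $q$-th cohomology sheaf of $\mathcal L_p^{k,\bullet}$.

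**Theorem 1.1.** *Let $X$ be as above and let $0\le k,q\le n$.*

(i) *For every $1\le p\le\infty$ the $\mathcal O_X$-module $\mathcal H_p^{k,q}$ is coherent.*

(ii) *Every point of $X$ has a neighborhood over which the isomorphism class of $\mathcal H_p^{k,q}$ is a step function of $p\in[1,\infty]$ with finitely many jumps.*

Thus the exponents for which the $\bar\partial_w$-equation is solvable at a given point form a finite union of intervals and points. Coherence cannot be replaced by finite dimensionality of the stalks. Indeed, suppose that $\varphi$ is not locally exact on a surface $S$. Then slicing shows that $h(t)\varphi$ is not locally exact on $S\times\mathbb C$ for any holomorphic $h\ne0$.

**Corollary 1.2.** *Let $X$ be compact and let $L$ be a Hermitian holomorphic vector bundle on $X$. For $1\le p\le\infty$ and all $k,q$, the operator $\bar\partial_w$ on $L$-valued $L^p$-forms has closed range, and its cohomology $H^{k,q}_{w,p}(X,L)$ is finite dimensional. For $p<\infty$ the same holds for $\bar\partial_s$, and*
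$$H^{k,q}_{s,p}(X,L)^*\cong H^{n-k,n-q}_{w,p'}(X,L^*),\qquad 1/p+1/p'=1 .$$

For $p=2$ it follows that both extensions have a Hodge decomposition and a bounded $\bar\partial$-Neumann operator on every compact Hermitian space.

**Corollary 1.3.** *Let $U\subset X$ be Stein, $q\ge1$ and $1\le p\le\infty$. A closed form in $\mathcal L_p^{k,q}(U)$ is exact if and only if it is locally exact. If $U$ has only finitely many singular points, the exact forms have finite codimension among the closed ones.*

So at every isolated singularity, finitely many linear conditions take the place of the single condition of [ALRSW]. This includes the case of bounded forms.

The difficulty is that the metric degenerates at many different scales, and that the exponent is critical at some of them. We replace $\mathcal L_p^{k,\bullet}$ by the Dolbeault complex of a free complex on $\mathbb C^N$ whose norms are essentially constant on balls of a variable radius $\rho$. We then enlarge $\rho$ in finitely many steps until it is constant. In each step only one smooth submanifold is visible in each ball, and a Koppelman formula reduces the problem to a half-line. Critical exponents produce logarithmic weights, which we control by o-minimality.

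Several ingredients are adapted from elsewhere:

- the weighted integral formulas of [BA, A];
- Oka's proof of coherence and Hironaka's maximal contact;
- the décalage of [BO];
- the nonstandard approach to uniform bounds of [DS];
- Rosenlicht's asymptotic integration [Ro].

The induction over scales is close in spirit to Mostowski's Lipschitz stratifications [M]. The proof gives no closed formula for the sheaves or for the jumps in (ii).

The paper is organised as follows. Section 2 contains preliminaries. In Section 3 we formulate the inductive step and describe its geometry. Section 4 contains the homotopy formulas. In Section 5 we construct the finite models and prove the results above. Two estimates for definable functions are collected in an appendix.

## 2. Preliminaries

Theorem 1.1 is local, so we assume that $0\in X\subset\mathbb C^N$ with $n<N$, and we use the Euclidean metric. Put $\mathcal A=\mathbb C\{z_1,\dots,z_N\}$. Points $z$ and radii $s>0$ are always small, and we shrink their range finitely many times without comment.

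### 2.1. Weights

*Definable* means definable in the o-minimal structure $\mathbb R_{an,\exp}$ [DMM]. For $0\ne g\in\mathcal A$ put
$$\|g\|_{z,s}=\max_{|\alpha|\le\operatorname{ord}_0g}|\partial^\alpha g(z)|\,s^{|\alpha|}\asymp\sup_{B(z,s)}|g| .$$
A *weight* is a function comparable to $\exp W(\xi(z,s))$, where $W$ is definable and Lipschitz, and
$$\xi(z,s)=(\log\|g_1\|_{z,s},\dots,\log\|g_l\|_{z,s},\log s)$$
for some $g_i\in\mathcal A$. A weight changes by a bounded factor when $z$ moves by $s$ or when $s$ is doubled.

Products, real powers and maxima of weights are weights. So is the supremum or infimum of a definable family of weights with a common Lipschitz constant, unless it is identically $0$ or $\infty$. By Lemma 6.1 the same holds for the $L^p$-norm with respect to a real parameter.

The exponent $p$ ranges over an interval $\Pi$, possibly a point. The values $1$ and $\infty$ are treated as one-point intervals. The functions $W$ may depend definably on $p$, but holomorphic germs may not. All constants are uniform in $p$. We subdivide $\Pi$ finitely many times. For part (i) of the theorem one may take $\Pi$ to be a point throughout.

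### 2.2. Infinitesimal balls

We work in a polysaturated nonstandard extension. We write $a\lesssim b$ if $a\le Cb$ with $C$ standard, and $a\ll b$ if $a/b$ is infinitesimal. Recall the compactness principle: if the extensions of some standard subsets of $S$ cover ${}^*S$, then finitely many of these subsets cover $S$.

An *infinitesimal ball* $B$ consists of infinitesimal $z_0$ and $s_0>0$, together with an exponent $p\in{}^*\Pi$. Standard objects attached to $B$ need only be defined on a standard subinterval of $\Pi$ whose extension contains $p$. The *core* of $B$ is the set $|z-z_0|\ll s_0$.

Put $\zeta=(z-z_0)/s_0$. Let $\mathcal O^\circ$ be the local ring of internal holomorphic functions with finite supremum on $|\zeta|<\delta$ for some standard $\delta>0$. All statements "on $B$" refer to such germs, so that $\delta$ may be decreased. For a complex $\mathcal C$ with seminorms on balls, $\mathcal C^\circ$ denotes the germs of internal sections with finite seminorm.

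For $0\ne g\in\mathcal A$ write $\|g\|=\|g\|_{z_0,s_0}$. The standard part $\bar g$ of $g/\|g\|$ is a nonzero polynomial in $\zeta$ of degree at most $\operatorname{ord}_0g$. Hence $\|gh\|\asymp\|g\|\|h\|$. We call $g$ a *$B$-unit* if $\bar g(0)\ne0$.

**Lemma 2.1.** *Let $a$ be a matrix over $\mathcal A$, let $\gamma_i\in{}^*\mathbb R_+$, and put $\Lambda=\prod_i\gamma_i\mathcal O^\circ$. Every solution $h\in\Lambda$ of $ah=0$ is a finite $\mathcal O^\circ$-linear combination of elements $\lambda v\in\Lambda$, where $\lambda\in{}^*\mathbb C$ and $v$ is a solution with entries in $\mathcal A$.*

*Proof.* We use induction on $N$. Treating the rows one after another, we may assume that there is only one row, and that $\gamma_1\|a_1\|\neq0$ is maximal among the $\gamma_i\|a_i\|$. Put $P=a_1$. The trivial solutions $\gamma_i(a_ie_1-Pe_i)/\|P\|$ lie in $\Lambda$. They generate all solutions if $P$ is a $B$-unit, and in particular if $N=0$.

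Otherwise choose the direction of $z_N$ generically. Then $P$ is $z_N$-regular, and
$$|\partial_N^lP(z_0)|\asymp\max_{|\alpha|=l}|\partial^\alpha P(z_0)|,\qquad l\le\operatorname{ord}_0P .$$
Let $R\gtrsim s_0$ be infinitesimal. On the ball $(z_0,R)$ the reduction of $P$ has degree $l\geq1$, and it has the same degree on the $\zeta_N$-axis. So the reduction of $g_R=\partial_N^{l-1}P$ on that ball is affine with nonzero slope in $\zeta_N$.

Use $\zeta'$ and $\psi=g_{s_0}/\|g_{s_0}\|$ as coordinates on $B$. By Weierstrass division we may subtract trivial solutions from $h$ so that each $h_i/\gamma_i$, $i\ge2$, is a polynomial in $\psi$. Its coefficients lie in the ring $\mathcal O'^\circ$ of the ball $(z_0',s_0)$.

Consider a root of $P(z_0',\cdot)$ outside the core, at distance $R$ from $z_0$. By Rouché's theorem the cluster of roots at distance $\ll R$ from it continues to a cluster $\{z^j(z')\}$ for $|z'-z_0'|<\delta s_0$. Moreover
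$$|g_R(z^j(z'))-g_R(z_0)|\asymp\|g_R\|_{z_0,R}\gtrsim\|g_R\|.$$
Hence
$$\prod_j\frac{g_R(z)-g_R(z^j(z'))}{g_R(z_0)-g_R(z^j(z'))}$$
is a polynomial in $g_R/\|g_R\|$ over $\mathcal O'^\circ$ which equals $1$ at $z_0$. Let $\chi$ be the product of these polynomials over all clusters outside the core.

For $i\ge2$ we now have $\chi h_i=\sum_lx_{il}\tau_l$ with $\tau_l\in\mathcal A$ and $x_{il}\in\gamma_i\|\tau_l\|^{-1}\mathcal O'^\circ$. The function $\sum_{i\ge2}\chi h_ia_i$ vanishes, with multiplicities, at all roots of $P(z',\cdot)$. So its remainder modulo $P$ is zero. This is a linear system for the $x_{il}$ with coefficients in $\mathbb C\{z'\}$, to which the induction hypothesis applies.

A standard solution $x$ of this system gives a standard solution
$$v_i=\sum_lx_{il}\tau_l\quad(i\ge2),\qquad v_1=-\sum_{i\ge2}v_ia_i/P$$
of the original equation. The bound for $v_1$ follows from the multiplicativity of $\|\cdot\|$. Since $\chi$ is a unit of $\mathcal O^\circ$, the lemma follows. ∎

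The lemma also holds for relations between elements of a finitely generated $\mathcal A$-module. To see this, add the defining relations of the module as further columns, with sufficiently large $\gamma_i$.

### 2.3. Scales

For $0\ne P\in\mathcal A$ and $1\le J\le\operatorname{ord}_0P$ put
$$\sigma_J(P)=\max_{|\alpha|<J}\ \min_{J\le|\beta|\le\operatorname{ord}_0P}\big|\partial^\alpha P/\partial^\beta P\big|^{1/(|\beta|-|\alpha|)} ,$$
where a quotient with zero denominator counts as $\infty$. For larger $J$ put $\sigma_J(P)=1$. The definition gives
$$s_0\lesssim\sigma_J(P)(z_0)\iff\operatorname{mult}_0\bar P<J,\qquad \sigma_J(P)(z_0)\lesssim s_0\iff\deg\bar P\ge J, \tag{2.1}$$
$$\sigma_J(P)(z)\ge s\,\frac{|\partial^\alpha P(z)|s^{|\alpha|}}{\|P\|_{z,s}},\qquad|\alpha|<J,\ |\alpha|\le\operatorname{ord}_0P . \tag{2.2}$$
The degree of $\bar P$ is invariant under translations. Hence $\sigma_J(P)(z')\lesssim\sigma_J(P)(z)+|z-z'|$, and $\sigma_J(P)$ is comparable to a Lipschitz function.

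A *scale* is a Lipschitz function $\rho\ge0$ comparable to an expression built by maxima and minima from functions $\sigma_J(P)$ and $|g|$, with $P,g\ne0$.

For a scale $\rho$, the function $\max(\rho(z),s)$ is a weight. To see this, evaluate it at a point of $B(z,s)$ where each of the finitely many germs $g$ involved satisfies $|g|\asymp\|g\|_{z,s}$. For $s'\ge s$ we have $\|g\|_{z,s'}\asymp\max_{|\alpha|\le\operatorname{ord}_0 g}\|\partial^\alpha g\|_{z,s}s'^{|\alpha|}$. Therefore $w(z,\max(\rho(z),s))$ is a weight whenever $w$ is.

### 2.4. Models

A *model at scale $\rho$* is a bounded complex $(E,D)$ of finite free $\mathcal A$-modules with a homogeneous basis $e_i$ and a pointwise norm
$$\Big|\sum v_ie_i\Big|=\max_i|v_i|\,w_i(z,\rho(z)),$$
where the $w_i$ are weights and $|D|\lesssim1/\rho$. By Section 2.3 we may assume that $w_i(z,s)\asymp|e_i|$ for $s\le\rho(z)$.

Let $\mathcal L(E)$ be the complex of $E$-valued $(0,*)$-forms $f$ on $\{\rho>0\}$ such that $f$ and $df=(\bar\partial+D)f$ are in $L^p$ on compact subsets of $\mathbb C^N$. On $B(z,s)$ we give an element of total degree $i$ the norm
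$$s^{i-2N/p}\big(\|f\|_{L^p}+s\|df\|_{L^p}\big).$$
This amounts to rescaling to the unit ball and multiplying the norm of $E^j$ by $s^j$. We always use this normalization on balls, also for $\mathcal L_p^{k,\bullet}$.

More generally, consider bounded complexes of $\mathcal O$-modules on $\Omega=\{\rho>0\}$ with seminorms on the balls $B(z,\delta\rho(z))$. We require that restrictions, differentials and multiplication by bounded holomorphic functions are bounded uniformly in $z$.

Such a complex is *uniformly exact* in a given degree if for each small $\delta$ there is $C$ such that every cycle of norm at most $1$ on $B(z,\delta\rho(z))$ has a primitive of norm at most $C$ on $B(z,\rho(z)/C)$. An *equivalence at scale $\rho$* is a uniformly bounded map whose cone is uniformly exact in degrees $\ge-M$. The number $M=M(N)$ is fixed in the next proof.

**Lemma 2.2.** *Consider two complexes of the form $\mathcal L(E)$ or $\mathcal L_p^{k,\bullet}$, consisting of forms on subsets of $\Omega$. If they are joined by a chain of equivalences at scale $\rho$, in either direction, then their cohomology sheaves in degrees $q\ge0$ are isomorphic near $0$.*

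*Proof.* Let $\bar\Omega$ be the spectrum of the algebra of bounded functions on $\Omega$ that are uniformly continuous for the metric $|dz|/\rho$. It is compact, and the coordinates extend to a map $\varpi:\bar\Omega\to\mathbb C^N$.

For each small $\delta$ we can cover $\Omega$ by balls of radius $\delta\rho$ that fall into $C_N$ families of well separated balls. For small $\delta$ such a cover refines any given finite open cover of $\bar\Omega$. So the covering dimension of $\bar\Omega$ is less than $C_N$, and hence so is its cohomological dimension [G, II.5.13]. Put $M=C_N+1$.

For a complex $\mathcal C$ and $c\in\mathbb Z$ we define a complex of sheaves $\mathcal C_c$ on $\bar\Omega$. A germ at $\omega$ is a section defined on the balls $B(z,\delta\rho(z))$ with $z$ near $\omega$, for some $\delta$. We require that its norms, multiplied by $\rho(z)^{2N/p-c}$, lie in $\ell^p$ over every uniformly separated set of centers.

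Given $\delta$ and a large $C$, the point $\omega$ has arbitrarily small neighborhoods contained in a union of balls $B(z_j,\rho(z_j)/2C)$ for which the balls $B(z_j,\delta\rho(z_j))$ are disjoint. Solving on each ball separately, we see that uniform exactness of $\mathcal C$ implies exactness of $\mathcal C_c$. Hence for $q\ge0$ an equivalence induces an isomorphism on
$$\operatorname{Im}\big(R^q\varpi_*\mathcal C_q\to R^q\varpi_*\mathcal C_{q-1}\big). \tag{2.3}$$

For the complexes in the statement, $\mathcal C_c$ is fine, since it is a module over the bounded functions with gradient $O(1/\rho)$. Its direct image consists in degree $i$ of the forms $f$ with $\rho^{i-c}f$ and $\rho^{i+1-c}df$ locally in $L^p$. So (2.3) is the sheaf of closed $L^p$-forms of degree $q$ modulo those with a primitive in $L^p$. ∎

## 3. Enlarging the scale

### 3.1. The inductive step

The *rank* of a homogeneous polynomial is the dimension of the smallest space of linear forms in which it can be expressed. If the polynomial has degree $J$, this space is spanned by its derivatives of order $J-1$. It contains the corresponding space of every factor. Let $\operatorname{rk}_BP$ be the rank of the lowest homogeneous part of $\bar P$.

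For $1\le m\le N$ let $\mathcal S_m$ be the set of finite minima of scales $\max_\Lambda\sigma_1(P_\Lambda)$ of the following kind. The index $\Lambda$ runs through finitely many linear surjections $\mathbb C^N\to\mathbb C^{N-m}$, and $P_\Lambda\ne0$ depends only on $\Lambda z$. We require that every $m$-dimensional space of linear forms meets the image of some $\Lambda^*$ trivially. Note that $\mathcal S_N=\{1\}$.

**Lemma 3.1.** (a) *For each analytic germ $Y$ of codimension $>m$ there is $\theta\in\mathcal S_m$ that vanishes on $Y$.*

(b) *For each $\theta\in\mathcal S_m$ there is $P\neq0$ such that $\theta(z_0)\ll s_0$ implies $\operatorname{rk}_BP>m$.*

*Proof.* A generic $\Lambda$ is finite on $Y$, so $\Lambda(Y)$ lies in a hypersurface. By compactness of the Grassmannian, finitely many such $\Lambda$ satisfy the requirement. This proves (a).

For (b), let $P$ be the product of all the $P_\Lambda$. If $\theta(z_0)\ll s_0$, then for one of the families all the $\bar P_\Lambda$ vanish at $0$. So the space of linear forms attached to $\bar P$ meets the image of every $\Lambda^*$ in that family nontrivially. ∎

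**Proposition 3.2.** *Let $E$ be a model at scale $\rho$. Suppose that for some $P\ne0$, $1\le m\le N$, $J\ge1$ and $\theta_0\in\mathcal S_m$,*
$$\rho(z_0)\ll s_0\ \Longrightarrow\ \operatorname{rk}_BP\ge m,\qquad\text{and}\qquad\rho\gtrsim\min(\sigma_J(P),\theta_0). \tag{3.1}$$
*Then there are $\theta\in\mathcal S_m$ and a model $F$ at scale*
$$\rho'=\max\big(\rho,\min(\sigma_{J+1}(P),\theta)\big)$$
*such that $\mathcal L(E)$ and $\mathcal L(F)$ have isomorphic cohomology sheaves in degrees $\ge0$.*

The proof is completed in Section 5.3. Until then we assume (3.1).

An infinitesimal ball is *regular* if $s_0\lesssim\rho(z_0)$. It is *singular* if
$$\rho(z_0)\ll s_0\lesssim\min(\sigma_{J+1}(P),\theta)(z_0)\quad\text{for every }\theta\in\mathcal S_m.$$
It is *good* if it is regular or singular. We use compactness in the following form.

**(C)** *Consider pairs $(z,s)$, together with $p$ and possibly further data such as a cycle on $B(z,s)$. Suppose that some standard sets cover all nonstandard data over good balls. Then for a suitable $\theta$, finitely many of these sets cover all data with $z,s$ small and $s\le\rho'(z)$.*

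To see this, add to the cover the sets $\{|z|+s>\delta\}$ and $\{s>\rho'(z)\}$ for all $\delta$ and $\theta$. In particular, exactness on all good balls implies uniform exactness at some scale $\rho'$. Decreasing $\theta$ later does not affect such conclusions.

### 3.2. Taylor expansions on a singular ball

Let $B$ be singular. By (2.1) and (3.1), $\operatorname{mult}_0\bar P=J$. Choose derivatives $\phi_1,\dots,\phi_m$ of $P$ of order $J-1$ whose reductions vanish at $0$ and have independent differentials there. We choose them with $\|\phi_\nu\|s_0^{J-1}\asymp\|P\|$.

Put $y_\nu=\phi_\nu/\|\phi_\nu\|$, and complete $y$ to coordinates $(t,y)$ on $B$ by generic linear functions $t$. Let $Z$ be the submanifold $y=0$ of $B$. Let $\mathfrak p\subset\mathcal A$ be the prime ideal of germs vanishing on $Z$, and let $K$ be the fraction field of $\mathcal A/\mathfrak p$. The variety of $\mathfrak p$ has codimension $m$, and we may assume that it is finite over the $t$-space.

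**Lemma 3.3.** (a) *Every nonzero element of $K$ is holomorphic on $Z$, with modulus constant up to finite factors.*

(b) *For $0\ne g\in\mathcal A$ and $d\ge1$ there is an identity in $\mathcal A$*
$$\pi g=\sum_{|\mu|<d}\pi_\mu\phi^\mu+\sum_{|\mu|=d}g_\mu\phi^\mu, \tag{3.2}$$
*where $\pi$ is a $B$-unit, each $\pi_\mu$ is a $B$-unit or zero, and every term has norm $\lesssim\|\pi g\|$.*

(c) *For $h\in K[\phi]$ of degree $<d$ there are $f\in\mathcal A$ and a $B$-unit $\pi$ with $f\equiv\pi h$ modulo $(\phi)^d$ and $\|f\|\lesssim\|\pi\|\sup|h|$.*

*Proof.* (a) A nonzero standard germ $g(t)$ is a $B$-unit. Otherwise the variety of $(\mathfrak p,g)$, which has codimension $>m$, would meet the core. By Lemma 3.1(a) this is impossible on a singular ball.

The moduli of the roots of a monic polynomial are determined up to bounded factors by the moduli of its coefficients. Apply this to the minimal polynomial of an element of $K$, and use that $Z$ is connected.

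(b) Write $g=g(t,0)+\sum h_\nu\phi_\nu$ on $B$. This is a relation between $g$, $1$ and the $\phi_\nu$. Its coefficients are bounded by $1$, $\sup_Z|g|$ and $\|g\|/\|\phi_\nu\|$. If $g\in\mathfrak p$ we omit the entry $1$.

Decompose this relation by Lemma 2.1. Since $\mathcal O^\circ$ is local, one of the normalized standard relations has a unit as first entry. This gives $\pi g=\pi_0+\sum g_\nu\phi_\nu$ with the required bounds and with $\|\pi_0\|\lesssim\|\pi\|\sup_Z|g|$. Restricting to $Z$ and using (a), we see that $\pi_0$ is a $B$-unit when $g\notin\mathfrak p$. Now iterate.

(c) Taylor expansion at fixed $t$ identifies $\mathcal A_{\mathfrak p}/\mathfrak p^d\mathcal A_{\mathfrak p}$ with $K[\phi]/(\phi)^d$. So $g_1h\equiv f_1$ for some $f_1,g_1\in\mathcal A$ with $g_1\notin\mathfrak p$. This is a relation between $f_1$, $g_1$ and the $\phi^\mu$ with $|\mu|=d$. As in (b) it gives a standard relation $\pi f_1\equiv g_1f$ with the required bound. Finally, $g_1$ is not a zero divisor modulo $(\phi)^d$. ∎

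### 3.3. Estimates on all balls

We need versions of the estimates on $B$ that hold on every ball. A *control* for a good ball $B$ is a standard function
$$\Theta(z,s)=w(z,s)\,\|\pi\|_{z,s}/|\pi(z)|,$$
where $\pi$ is a $B$-unit and $w\ge2$ is a weight that is finite at $(z_0,s_0)$. Products of controls are comparable to controls. We write $a\preceq b$ if $a\lesssim\Theta b$ for some control and all $(z,s)$. We write $a\approx b$ if $a\preceq b\preceq a$. On $B$ these relations become $\lesssim$ and $\asymp$.

An inequality between weights that holds at $(z_0,s_0)$ holds everywhere in the sense $\preceq$. The same is true uniformly for definable families with a common Lipschitz constant. Also $|\pi|\approx\|\pi\|_{z,s}$ for each $B$-unit $\pi$.

Together with (2.1) and (2.2), this shows that every scale $\theta$ with $\theta(z_0)\gtrsim s_0$ satisfies $\theta\succeq s$. For the functions $|g|$ one uses that $|g(z_0)|\gtrsim s_0$ makes $g$ a $B$-unit.

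Put
$$\kappa(z,s)=\min(1,\rho(z)/s).$$
If $B$ is regular, then $\kappa\approx1$. If $B$ is singular, we regard $|y|=\max_\nu|\phi_\nu(z)|/\|\phi_\nu\|_{z,s}$ as a function of $(z,s)$. Then (2.2) and (3.1) give $\kappa\succeq|y|$.

**Lemma 3.4.** *Let $B$ be singular.*

(a) *For every weight $w$ there is $\bar w=\exp W(\xi(z,s),\log r)$, with $W$ definable and Lipschitz, such that $w(z,rs)\approx\bar w$ uniformly for $|y|\le r\le1$, $r>0$.*

(b) *We have $\kappa\approx\max(\epsilon,|y|)$, where $\epsilon\le1$ is a weight or zero.*

*Proof.* (a) It suffices to treat $w=\|g\|_{z,s}$. In this proof, norms without subscripts are taken at $(z,s)$. Take (3.2) with $d>\operatorname{ord}_0g$ and put
$$\bar w(r)=\max_{|\mu|<d}r^{|\mu|}\|\pi_\mu\phi^\mu\|/\|\pi\| .$$
Since $\deg\bar g<d$, we have $\bar w(1)\approx\|g\|$. The remainder terms in (3.2) have norm $\preceq\|\pi\|\bar w(1)$. The upper bound now follows from $\|\phi_\nu\|_{z,rs}\lesssim r\|\phi_\nu\|$.

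For the lower bound, let $\Theta$ be a control for these inequalities, for the units in (3.2), and for the Jacobian of $(t,y)$. Let $C$ be large. If $r\ge\Theta^{-C}$, both sides are $\approx\|g\|$.

If $r<\Theta^{-C}$, the slice $t=\text{const}$ of $B(z,rs)$ contains a polydisc of radius $r\Theta^{-C_1}$ in the coordinates $y$. On it, $\pi g$ differs from the polynomial $\sum\pi_\mu(z)\phi^\mu$ in $y$ by at most $\Theta^{C_2}r\|\pi\|\bar w(r)$. The supremum of this polynomial there is at least $\Theta^{-C_2}\|\pi\|\bar w(r)$. The constants $C_1$ and $C_2$ do not depend on $C$, so the lower bound follows.

(b) Apply (a) to the weight $\max(\rho,s)$. This gives $\max(\kappa,r)\approx\bar\kappa(r)$ for $|y|\le r\le 1$. Put $\epsilon=\inf_r\bar\kappa(r)$. Evaluation at a point of $Z$ shows that $\bar\kappa(r)\asymp\max(\epsilon,r)$ on $B$, uniformly in $r$. Hence $\bar\kappa(r)\approx\max(\epsilon,r)$. Let $r$ decrease to $|y|$ and use $\kappa\succeq|y|$. ∎

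### 3.4. A twist

Consider pairs $(\psi,\omega)$ of a germ and a weight with $|\psi|\lesssim\omega\kappa$ everywhere. On each good ball, one such pair satisfies $|\psi|\asymp\omega\kappa$ at $(z_0,s_0)$. Indeed, by Lemma 3.4(b) we can take $\psi=\pi\phi_\nu$ or $\psi=\pi$ for a suitable $B$-unit $\pi$. On a regular ball we take $\psi=\pi$. By (C) there are finitely many pairs with $\max_j|\psi_j|/\omega_j\asymp\kappa$ for $s=\rho'(z)$.

Form the Koszul cochain complex of the powers $\psi_j^b$ and omit its first term $\mathcal A$. Give the basis element indexed by $I\ne\emptyset$ the degree $|I|-1$ and the norm
$$\rho^{1-|I|}\prod_{j\in I}(\omega_j\kappa)^{-b},\qquad s=\rho'(z).$$
Tensoring $E$ with this complex gives a model $E'$ at scale $\rho$.

The natural map $\mathcal L(E)\to\mathcal L(E')$ is an equivalence at scale $\rho$. Indeed, on each ball $B(z,\delta\rho(z))$ some $|\psi_j|$ is comparable to $\omega_j\kappa$, and division by $\psi_j^b$ contracts the cone.

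We replace $E$ by $E'$ with $b$ large. On every singular ball we then have $|e_i|\asymp w_i(\kappa)$ for functions $w_i$ of one variable, where
$$(r'/r)^a\lesssim w_i(r)/w_i(r')\lesssim(r'/r)^{a'},\qquad\epsilon\le r\le r'\le1 . \tag{3.3}$$
The integers $a\le a'$ do not depend on the ball, and $a$ is as large as we wish in terms of $N$.

Put $A=4a'$ and $\tau=-\log\kappa$. For a holomorphic section $v$ of $E$ on $B(z,s)$ and for $u\ge0$, let
$$n_u(v)=\big\|\,|v|\,e^{-A|\tau-u|}\big\|_{L^p},$$
with the normalization of Section 2.4.

**Lemma 3.5.** *Let $B$ be good, and let finitely many $v\in E$ be given. There are a $B$-unit $\pi$ and definable Lipschitz functions $W_v$ such that $n_u(\pi v)\lesssim\exp W_v(\xi(z,s),u)$ for all $z,s,u$. On $B$ the two sides are comparable.*

*Proof.* If $B$ is regular, then $|v|e^{-A|\tau-u|}\preceq e^{-Au}\max_i\|v_i\|_{z,s}w_i(z,s)$. The denominator of the control is cancelled by multiplying with $\pi$.

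If $B$ is singular, apply Lemma 3.4 to the weight $\max_i\|v_i\|_{z,s}w_i(z,s)$. This gives
$$|v|e^{-A|\tau-u|}\preceq\bar w(r)\,e^{-A|u+\log r|},\qquad r=\max(\epsilon,|y|).$$
Change variables to $(t,y)$. The Jacobian is $\approx1$, and by o-minimality the number of regular preimages is bounded. After multiplication by $\pi$ we therefore obtain a weight times the $L^p(dy)$-norm of the right-hand side. This norm is finite because $A>a'$, and it has the required form by Section 2.1. On $B$ the pointwise estimate is sharp on a fixed proportion of each set $\kappa\asymp r$. ∎

## 4. Homotopy formulas

### 4.1. A complex on the half-line

Let $0=u_0<u_1<\dots<u_l$ be definable Lipschitz functions of $\xi(z,s)$ with $u_{j+1}\ge u_j+1$. We call them *vertices* and choose them in Section 5.1. Let $U(x)$, $x\ge0$, be the piecewise affine function with $U(j)=u_j$ and with slope $1$ for $x\ge l$.

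Let $\mathcal M$ be the complex of forms in $x\in[0,\infty)$ with values in holomorphic sections of $E$, with differential $d_x+D$. We require the forms to be *eventually constant*: for large $x$ they contain no $dx$ and do not depend on $x$. On $B(z,s)$ we pass to the variable $u=U(x)$ and write $f=f_0+du\wedge f_1$. We use the graph norm associated with
$$\|f\|=\big\|n_u(f_0)+e^un_u(f_1)\big\|_{L^p(du)} .$$

Let $\chi_0$ be a smooth function that increases from $0$ to $1$ on $[0,1/10]$ and is constant elsewhere. Put
$$\operatorname{ev}f=\int_x(d_x+\bar\partial)\chi_0(U-\tau)\wedge f .$$
Thus $\operatorname{ev}f$ is an average of the pullbacks of $f$ to the graphs $u=\tau+c$ with $0\le c\le1/10$. Since $|d\tau|\lesssim1/\kappa$ on the rescaled ball, this is a bounded chain map $\mathcal M\to\mathcal L(E)$.

If $U-\tau$ is replaced by a function at bounded distance with the same derivative bounds, the map changes by a bounded homotopy. The homotopy is integration against the difference of the two cut-off functions. So for $s=\delta\rho'(z)$, the maps on the individual balls are homotopic to one global map, obtained by substituting $s=\rho'(z)$ in $U$ and $\tau$. For the same reason, on a singular ball we may take $\kappa=(\epsilon^2+\sum|y_\nu|^2)^{1/2}$.

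**Proposition 4.1.** *On every good ball, $\operatorname{ev}:\mathcal M^\circ\to\mathcal L(E)^\circ$ is a quasi-isomorphism.*

On a regular ball $n_u\asymp e^{-Au}n_0$. Integration from $u=0$ then retracts $\mathcal M^\circ$ onto the holomorphic sections of $E$, and the claim is the Dolbeault lemma.

Now let $B$ be singular. Let $\mathcal V^\circ$ be the larger complex of forms in $du$ and $d\bar t$ that are holomorphic in $y$ and of class $L^p$ in $(t,u)$. Its differential is $d_u+D+\bar\partial_t$, and there is no condition at $u=\infty$. The proposition follows from Lemmas 4.2 and 4.4.

### 4.2. The Koppelman formula

**Lemma 4.2.** *The map $\operatorname{ev}:\mathcal V^\circ\to\mathcal L(E)^\circ$ is a quasi-isomorphism.*

*Proof.* We first disregard $D$ and $t$, and construct a homotopy inverse and homotopies for $d_u$ and $\bar\partial_y$. They act in the same way on each component of $E$. We check that they are bounded for the norms multiplied by $\kappa^{-c}$ or $e^{cu}$, with $|c|$ bounded in terms of $N$. We also check that the homotopies gain one factor $\kappa$ or $e^{-u}$.

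Let $\chi$ be a cut-off function equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Put
$$b=\frac{\bar\eta\cdot d\eta}{2\pi i(|\eta|^2-\bar\eta\cdot y)},\qquad Qf=\pm\int_\eta(d_u+\bar\partial_\eta)\chi(e^u|\eta|)\wedge b\wedge(\bar\partial b)^{m-1}\wedge f(\eta).$$
This is a chain map to forms in $u$ whose values are holomorphic for $|y|<2e^{-u}$.

Apply the Koppelman formula [BA, A] with the weight factor
$$\chi-\bar\partial\chi\wedge\sum_{j<m}b\wedge(\bar\partial b)^j,\qquad\chi=\chi(e^{c}|\eta|/\kappa(y)),$$
where $\bar\partial$ acts on both variables, and average over $c\in[0,1/10]$. We obtain
$$1-\operatorname{ev}Q=\bar\partial H+H\bar\partial .$$
The kernel of $H$ is $O(|\eta-y|^{1-2m})$ and is supported in $|\eta|\le3\kappa(y)$. By the first inequality in (3.3) and Schur's test, $H$ gains a factor $\kappa$. If $\epsilon=0$, the same inequality shows that $f/|y|$ and $\bar\partial f$ are integrable. So the equations extend across $y=0$ and the formula applies.

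Next we modify $Q$ so that it takes values in $\mathcal V^\circ$. Split Taylor series in $y$ at degree $2a'$, and put $u_*=-\log\epsilon\le\infty$. By (3.3), a monomial with $|\mu|<2a'$ satisfies
$$n_u(y^\mu e_i)\asymp w_i(e^{-u})e^{-(|\mu|+2m/p)u}\qquad(u\le u_*),$$
and its norm decays like $e^{-Au}$ for $u\ge u_*$. If $v$ vanishes to order $2a'$, the Schwarz lemma gives
$$n_u(v)\lesssim e^{-a'(u-u')}n_{u'}(v),\qquad u\ge u' . \tag{4.1}$$

Fix a finite $u^0$ so large that $|\eta|\le3e^{-u^0}$ lies in the given ball. Let $Q'f$ be the sum of two terms:

- the lower part of $Qf$, pulled back by the retraction of $[0,\infty)$ onto $[u^0,u_*]$;
- the higher part of $Qf$, evaluated at $u^0$.

The Cauchy estimates show that $Q'$ is bounded. Integration in $u$ gives a homotopy from $\operatorname{ev}Q$ to $\operatorname{ev}Q'$. On the lower part it involves only intervals of bounded length. On the higher part its kernel is $O((\kappa(y)/|\eta|)^{2a'}|\eta|^{1-2m})$, supported in $|\eta|\gtrsim\kappa(y)$. So it gains a factor $\kappa$, by the second inequality in (3.3).

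On the coefficient of each $y^\mu$, the operator $Q'\operatorname{ev}$ is an average of pullbacks by maps $u\mapsto u'$. Here $u'=\min(u,u_*)+O(1)$ on the lower part, and $u'=O(1)$ on the higher part. The corresponding average of $\int_{u'}^uf_1$ is a homotopy to the identity. It gains a factor $e^{-u}$ by the estimates for $n_u$.

Hence the cone of $\operatorname{ev}$ has a contraction $h$ composed of these operators. Now restore $D$ and $\bar\partial_t$. Both commute with $\operatorname{ev}$, and $\bar\partial_t$ anticommutes with $h$. The anticommutator $[D,h]$ lowers the form degree in the cone. So
$$h\sum_{j\le m+2}(-[D,h])^j$$
contracts the cone for the total differential. Each factor $D$ raises the degree by one and loses one factor $\kappa$ or $e^{-u}$. Therefore every component of degree $-j\le0$ of the new contraction gains $j$ such factors, and is bounded. ∎

### 4.3. Elementary complexes on an interval

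Put $d=6a'$. For $v$ vanishing to order $d$ along $Z$ we have $n_u(v)\asymp e^{-Au}\sup|v|$. Here and below, $\sup|v|$ is computed with the constant norms $w_i(1)$. For arbitrary $v$ we have $n_u(v)\gtrsim e^{-Au}\sup|v|$ and $\sup|Dv|\lesssim\sup|v|$. So
$$n_u\big((Dv)_{\ge d}\big)\lesssim e^{-Au}\sup|v|\lesssim n_u(v). \tag{4.2}$$

The forms vanishing to order $d$ form a subcomplex, which we call the *high part*. The quotient is the *low part*. By (4.2) the graph norm is the sum of the graph norms of the two parts.

The low part takes values in the finite complex $G$ with basis $\phi^\mu e_i$, $|\mu|<d$. This basis is *orthogonal* for every $n_u$, meaning that the norm of a linear combination is comparable to that of its largest term. The matrix of $D$ has entries in $K$.

For fixed $u$, perform Gaussian elimination on $D$, always choosing a pivot that is largest relative to the norms. This splits $G$ over $K$ into an orthogonal sum of *pieces*. A piece is either one vector $e$ with $De=0$, or a pair $e$, $e'=De$. The choices of pivots depend on finitely many definable inequalities in $u$. So $[0,\infty)$ is a finite union of intervals $I$, on each of which one splitting works.

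By Lemma 3.3(a), the norms $w(u)$ and $w'(u)$ of $e$ and $e'$ may be taken definable and independent of $t$. After subdividing, we have $w'\le w$ or $w'\ge w$ throughout $I$.

Put
$$S(w_0,w_1)=\{v:\ w_0v,\ w_1\partial_uv\in L^p(I)\}.$$
In each degree, the domain of $d_u+D$ on a piece is a sum of such spaces and of weighted $L^p$-spaces. This is clear for a single vector. It is also clear when $w'\le w$, since $D$ is then bounded.

When $w'\ge w$, the lowest degree gives $S(w',we^u)$. In the next degree write $f=f_0e'+f_1\,du\,e$, and use $f_0$ and $g=\partial_uf_0-f_1$ as unknowns. The graph norm is then that of $S(w',we^u)\oplus L^p(w'e^u)$.

We subdivide once more, so that all the functions $w_0^{1/p'}w_1^{1/p}$ that occur are monotone.

A *ramp* is a function $\chi$ that increases from $0$ to $1$ on a bounded interval, with derivative proportional to a definable function, and is constant elsewhere.

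**Lemma 4.3.** *The following hold for every piece over $I$, with absolute constants.*

(a) *The graph of $d_u+D$ is complemented in $L^p\oplus L^p$.*

(b) *Send a form to its values at the two ends and the integral of its $du$-part. If $I$ is unbounded, use only eventually constant forms. The quotient seminorm, with values in $[0,\infty]$, has an orthogonal basis with integer coordinates. The same holds if only the values at the finite ends are recorded and all forms are allowed.*

(c) *Each basis vector in (b) has almost minimal representatives $f$ such that $f$ and $df$ are sums of terms $\pm\alpha e$ and $\pm\alpha e'$. Here $\alpha$ is $1$, $\chi$, $1-\chi$ or $d\chi$ for a ramp $\chi$. The bound holds term by term, even if $\chi$ and $1-\chi$ are replaced by the indicator functions of their supports.*

(d) *Let $I$ be unbounded and let $df$ be eventually constant. Then $f-dg$ is eventually constant for some $g$ that vanishes at the finite end of $I$ and depends linearly and boundedly on $f$.*

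In (c), "almost minimal" means of norm at most $C\mu+\delta$, where $\mu$ is the infimum and $\delta>0$ is arbitrary.

*Proof.* (a) It suffices to treat the graph of $\partial_u$ on $S(w_0,w_1)$. Introduce the variable $\sigma=\int w_0/w_1\,du$. Then both $v$ and $\partial_\sigma v$ carry the weight $w_0^{1/p'}w_1^{1/p}$. Suppose that this weight increases; the other case is symmetric.

The operator $(v_0,v_1)\mapsto\int_{\sigma'>\sigma}e^{\sigma-\sigma'}(v_0-v_1)\,d\sigma'$ is bounded from $L^p\oplus L^p$ to $S$. On the graph it differs from the identity by an operator with values in $\mathbb Ce^\sigma$. Extend that operator by the Hahn–Banach theorem and add it.

(b) It suffices to treat $S(w_0,w_1)$. Let $\mu(\alpha,\beta)$ be the infimum of the norms of functions $v$ with end values $\alpha,\beta$. For each of the three points $\alpha,\beta,0$, let $d_\alpha,d_\beta,d_0$ be its distance to the set formed by the other two. Compose $v$ with $\operatorname{dist}(\cdot,\{0,\beta\})$, with $\operatorname{dist}(\cdot,\{0,\alpha\})$ and with $\min(|\cdot|,d_0)$. This gives
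$$d_\alpha\mu(1,0)+d_\beta\mu(0,1)+d_0\mu(1,1)\le3\mu(\alpha,\beta).$$
Conversely, $(\alpha,\beta)$ is a combination of these three vectors with coefficients $O(d_\alpha)$, $O(d_\beta)$ and $O(d_0)$. Hence the two vectors with the smallest $\mu$ form an orthogonal basis.

(c) A ramp with $\chi'$ proportional to $w_1^{-p'}$ minimizes $\|w_1\chi'\|_p$ on a given interval. For $p=1$ take instead $\chi'$ constant on a short interval where $w_1$ is almost minimal. This settles the weighted $L^p$-spaces.

Let $v\in S$ equal $1$ at the left end. If $|v|\ge1/2$ throughout, the constant $1$ has norm at most twice that of $v$. Otherwise use $1-\chi$, with the ramp placed between the left end and the first point where $|v|=1/2$. The right end is treated in the same way, using the last such point.

(d) Suppose first that $D$ is bounded. Let $g$ be a primitive of $f_1$, taken from the end where the monotone weight in (a) is largest. Since the interval has $\sigma$-length at most $1$, this operation is bounded. Then $f-dg$ has no $du$-part, so it is eventually constant.

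If $w'\ge w$, let $g=D^{-1}f$, where $D^{-1}e'=e$ and $D^{-1}e=0$. Then $f-dg=D^{-1}df$.

In both cases, subtract from $g$ an eventually constant form with the same value at the finite end. The proof of (c) supplies such a form with the required bound. ∎

### 4.4. The tangential variables

**Lemma 4.4.** *The inclusion $\mathcal M^\circ\to\mathcal V^\circ$ is a quasi-isomorphism.*

*Proof.* By (4.2) we may treat the high and low parts separately. On the high part, the average of $\int_{u'}^u$ over $u'\in[0,1]$ retracts both complexes onto forms that are constant in $u$. There the Dolbeault lemma in $t$ applies.

On the low part put $d_v=d_u+D(t)$. In the bases of Section 4.3, this operator is independent of $t$ on each interval $I$. Its domain $\operatorname{Dom}_t$ on the half-line consists of the families of forms on the intervals whose end values match.

The matching conditions are linear over $K$. By Lemma 4.3(b), Gaussian elimination and Lemma 3.3(a), there is a bounded projection onto the matching end values that is holomorphic in $t$. Lift the correction to forms by Lemma 4.3(b), and combine it with Lemma 4.3(a). We obtain bounded operators $T_0,T_1:L^p\to\operatorname{Dom}_t$, holomorphic in $t$, such that
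$$f=T_0f+T_1d_vf,\qquad f\in\operatorname{Dom}_t .$$

This identity also holds for $f\in\mathcal V^\circ$. Indeed, $d_vf=df-\bar\partial_tf$ is a distribution in $t$ with values in $L^p$. On each $I$ the pair $(f,d_vf)$ takes values in the fixed graph, and its end values match. For $p=\infty$ we regard $f$ as an operator from $L^1(dt)$ to $L^\infty(du)$ when applying $T_i$.

It follows that
$$1-dT_1-T_1d=T_0-d_vT_1 ,$$
and the right-hand side is bounded from $L^p$ to $\operatorname{Dom}_t$. So the low part of $\mathcal V^\circ$ is homotopy equivalent to the subcomplex on which $d_vf$ and $\bar\partial_tf$ are separately in $L^p$.

The spaces $\operatorname{Dom}_t$ form a holomorphic direct summand of a trivial Banach bundle. Hence the Dolbeault lemma in $t$ reduces this double complex to its holomorphic sections. Finally, Lemma 4.3(d) shows that the quotient by the eventually constant sections is acyclic. ∎

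## 5. Finite models

### 5.1. Passing to cochains

Consider the graph with vertices $0,1,\dots,l,\infty$ and with edges between consecutive vertices. Let $\Gamma$ be its cochain complex with coefficients in $E$, and put $\mathcal G=\mathcal O\otimes\Gamma$. Evaluation at the vertices and integration over the edges define a chain map $R:\mathcal M\to\mathcal G$. On each ball we give $\mathcal G$ the quotient seminorm.

**Lemma 5.1.** *The vertices can be chosen so that on every good ball, $R$ is a quasi-isomorphism and every cycle of seminorm zero in $\mathcal G^\circ$ is a boundary.*

*Proof.* We first arrange that on every good ball
$$\|v\|\lesssim\|d_uv\| \tag{5.1}$$
for all eventually constant $v(u)$ that vanish at every vertex, including $\infty$. On a regular ball and on the high part, this follows by integration from the left.

Let $w(u)$ be the norm of one of the vectors $\phi^\mu e_i$ on a singular ball. By Lemmas 3.5 and 6.2 there are standard vertices such that on each edge
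$$|\log w(u)-c-\sigma u|\le u/8+O(1)$$
for some constants $c$ and $\sigma$. Integrate $d_uv$ from the right end if $\sigma\ge-1/2$, and from the left end otherwise. In both cases the kernel $w(u)/(w(u')e^{u'})$ is $O(e^{-3(u+u')/8})$, which gives (5.1).

By compactness as in (C), finitely many sets of vertices suffice for all good balls. Take their union, order the functions pointwise, and add $j$ to the $j$-th one. Inequality (5.1) survives the addition of vertices and their bounded displacement.

Let $f$ be a cycle with $Rf=0$, and put $v=\int_0^uf_1$. Then $v$ vanishes at all vertices and $dv=f$. By (5.1) the kernel of $R$ is acyclic. This proves the first claim.

Let $g$ be a cycle of seminorm zero. Its value at the vertex $0$ vanishes. By the first claim there is an internal sequence of cycles $f^j$ with $Rf^j=g$ and $\|f^j\|\le2^{-j}$. Put $v^j=\int_0^uf_1^j$, so that $dv^j=f^j$.

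The differences $v^j-v^{j+1}$ vanish at all vertices, so they have norm $\lesssim2^{-j}$. Also $v^j\to0$ locally in $u$. Hence $\|v^0\|\lesssim1$, and $g=dRv^0$. ∎

A *majorant* of $g\in\Gamma$ is a function $\nu$, either a weight or zero, that bounds the seminorm of $g$ on all balls up to a constant.

**Lemma 5.2.** *On a good ball, every element of $\mathcal G^\circ$ is a finite sum $\sum h_jg_j$, where $g_j\in\Gamma$ has a majorant $\nu_j$ and $h_j$ is internal holomorphic with $\nu_j(z_0,s_0)h_j\in\mathcal O^\circ$.*

*Proof.* Consider first the low part on a singular ball. Include the vertices in the subdivision of Section 4.3. By Lemma 4.3(b) and Gaussian elimination, the matching cochains on this finer graph have an orthogonal basis over $K$. By Lemma 3.3(a), suitably normalized multiples of these basis elements generate the low part. It therefore suffices to lift each of them, up to a unit, to a standard cochain whose majorant is sharp on $B$.

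By Lemma 4.3(c), such a basis element has almost minimal representatives $f=\sum\alpha_ih_i$. Here the $h_i\in G$ are defined over $K$, and the $\alpha_i$ are scalar forms on the intervals. Both $f$ and $df$ are bounded term by term.

Consider the $\mathbb C$-span of the $h_i$ and $Dh_i$. Choose a basis of it that is adapted to the filtration by the order of magnitude of $\sup|h|$. Apply Lemma 3.3(c) to this basis. We obtain a $\mathbb C$-linear lift $h\mapsto\tilde h\in\pi^{-1}E$ with $\sup|\tilde h|\lesssim\sup|h|$, where $\pi$ is a $B$-unit.

By linearity, $\tilde f=\sum\alpha_i\tilde h_i$ still has matching end values. Moreover
$$d\tilde f=\widetilde{df}+\sum\pm\alpha_i\big(D\tilde h_i-\widetilde{Dh_i}\big).$$
So by (4.2) both $\tilde f$ and $d\tilde f$ satisfy the same termwise bounds. Multiply by a common $B$-unit so that all coefficients lie in $E$ and Lemma 3.5 applies to them. The end values and integrals of the $\alpha_i$ are integers, so $g=R\tilde f$ is then a standard cochain.

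In the variable $x$, the intervals and the densities of the ramps belong to a standard definable family. Every member of this family with the same ordering of endpoints gives a representative of $g$ on every ball. Estimate its graph norm term by term using Lemma 3.5, and take the infimum over the family.

The logarithms of the integrands are Lipschitz in $\xi$, uniformly in the family, because $U$ and $\log\partial_xU$ are. By Section 2.1 the infimum is a weight or zero. It is the required majorant.

The high part is generated over $\mathcal O^\circ$ by the vectors $\phi^\mu e_i$, $|\mu|=d$, tensored with scalar cochains for the weight $e^{-Au}$. The operator $D$ is bounded there, so the last two paragraphs apply with pieces consisting of one vector. On a regular ball the same argument works with $d=0$. ∎

### 5.2. Resolutions

**Lemma 5.3.** *Let $\Gamma$ be a bounded complex of finitely generated $\mathcal A$-modules, and let $\mathcal G=\mathcal O\otimes\Gamma$ carry seminorms on balls as in Section 2.4. Suppose that on every good ball the conclusion of Lemma 5.2 holds, and that cycles of seminorm zero are boundaries. Then for a suitable $\theta$ there are a model $F$ at scale $\rho'$ and an equivalence $\mathcal O\otimes F\to\mathcal G$ at that scale.*

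*Proof.* We construct $F$ and a map $F\to\Gamma$ by descending induction on the degree, starting with $F=0$. On $B(z,s)$ the weights of $F$ are evaluated at $(z,s)$. At each stage the cone satisfies the conclusion of Lemma 5.2.

Let $\sum h_jg_j$ be a cycle of degree $q$ in the cone, on a good ball. Apply Lemma 2.1 to the relation $\sum h_j\,dg_j=0$. Take $\gamma_j=1/\nu_j(z_0,s_0)$, or any sufficiently large number if $\nu_j=0$. This expresses the cycle through standard cycles $\sum a_jg_j$ with majorants $\max_j\|a_j\|_{z,s}\nu_j$. The coefficients are bounded relative to these majorants.

If such a majorant is zero, the standard cycle has no component in $F$. It then has seminorm zero in $\mathcal G$, so all its multiples are boundaries and it can be discarded.

By (C), finitely many standard cycles with weights as majorants generate all cycles of degree $q$ modulo boundaries, with uniform bounds. Take them as the images of a basis of $F^q$, and take their majorants as the normalized weights. The cone becomes uniformly exact in degree $q$. The bound $|D|\lesssim1/\rho'$ holds because a majorant bounds the component in $F^{q+1}$. We stop at degree $-M$. ∎

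### 5.3. Proofs of the main results

*Proof of Proposition 3.2.* First twist $E$ as in Section 3.4. By Lemma 2.2 this does not change the cohomology. Then consider
$$\mathcal L(E)\xleftarrow{\ \operatorname{ev}\ }\mathcal M\xrightarrow{\ R\ }\mathcal G\longleftarrow\mathcal O\otimes F\longrightarrow\mathcal L(F).$$
The first two maps are equivalences at a suitable scale $\rho'$ by Proposition 4.1, Lemma 5.1 and (C). The third is given by Lemmas 5.1, 5.2 and 5.3. The last is an equivalence by the Dolbeault lemma in $L^p$, since the weights of $F$ are essentially constant on balls of radius $\rho'$ and $|D|\lesssim1/\rho'$. Now apply Lemma 2.2. ∎

*Proof of Theorem 1.1.* We may assume that $0\in X_{sing}$. Let $g_i$ define $X_{sing}$, and put $\delta=\max|g_i|^e$. If $e$ is large, the Łojasiewicz inequality shows that $X\cap B(x,\delta(x))$ is a graph with small slope over its tangent plane for all $x\in X_{reg}$ near $0$. Let $P\ne0$ vanish on $X$, and put $\rho=\max(\sigma_1(P),\delta)$. Then $\{\rho=0\}=X_{sing}$.

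Let $\Gamma$ be the module of germs of holomorphic $k$-forms on $\mathbb C^N$ modulo those that vanish on $X_{reg}$. Give $\mathcal G=\mathcal O\otimes\Gamma$ the norms of $L^p(X)$.

Consider an infinitesimal ball with $s_0\lesssim\rho(z_0)$. Either $X$ misses its core, or $s_0\lesssim\delta(z_0)$ and $X$ is a graph with bounded slope over a coordinate plane. In both cases $\mathcal G^\circ\to(\mathcal L_p^{k,\bullet})^\circ$ is a quasi-isomorphism, by the Dolbeault lemma. Moreover $\mathcal G^\circ$ is generated by the forms $dz_I$, with majorant $s^{2(n-N)/p}$.

The proof of Lemma 5.3, with these balls as the good ones and with $\rho'=\rho$, gives a model $E$ at scale $\rho$. By Lemma 2.2, $\mathcal L(E)$ has the cohomology sheaves $\mathcal H_p^{k,q}$ in degrees $q\ge0$.

The first condition in (3.1) holds with $m=1$. In general that condition implies $\rho\gtrsim\sigma_1(P)$ by (2.1), and hence the second condition with $J=1$. It also persists when $\rho$ is enlarged.

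Apply Proposition 3.2 successively for $J=1,\dots,\operatorname{ord}_0P$. We obtain a model at a scale $\rho\gtrsim\theta$ with $\theta\in\mathcal S_m$. By Lemma 3.1(b), the first condition in (3.1) now holds for $m+1$ and a new $P$.

After the case $m=N$ we have a model $F$ at a scale $\rho\gtrsim1$. Its weights are bounded above and below near $0$. So $\mathcal L(F)$ is the ordinary $L^p$-Dolbeault complex of $F$, and
$$\mathcal H_p^{k,q}\cong\mathcal H^q(\mathcal O\otimes F)$$
near $0$. The right-hand side is coherent, which proves (i).

Each step subdivides $\Pi$ into finitely many intervals, and on each interval the process ends after finitely many steps. On each of the final intervals, the underlying complex $F$ is independent of $p$. This proves (ii). ∎

*Proof of Corollaries 1.2 and 1.3.* The complex $\mathcal L_p^{k,\bullet}\otimes L$ is fine. So its global cohomology is the limit of a spectral sequence with terms $H^i(X,\mathcal H_p^{k,j}\otimes L)$.

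If $X$ is compact, these terms are finite dimensional by the Cartan–Serre theorem. A closed operator whose range has finite codimension in a closed subspace has closed range. For $p<\infty$, the Banach adjoint of $\bar\partial_s$ on $L^p$ is $\pm\bar\partial_w$ on $L^{p'}$ in the complementary bidegree. The closed range theorem now gives the rest of Corollary 1.2.

On a Stein open set $U$, Cartan's Theorem B shows that the cohomology in degree $q$ is $\mathcal H_p^{k,q}(U)$. For $q\ge1$ this coherent sheaf is supported in $X_{sing}$. Corollary 1.3 follows. ∎

## 6. Appendix – Integral estimates for definable functions

We use two results from [DMM, Sections 3 and 4], besides o-minimality.

1. Every definable function is piecewise a composition of field operations, roots, restricted analytic functions, $\exp$ and $\log$.
2. Consider a real closed subfield of ${}^*\mathbb R$ that contains $\mathbb R$ and is closed under restricted analytic functions. If one element is adjoined and the field is closed up again, the rational rank of its group of orders of magnitude grows by at most one.

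**Lemma 6.1.** *Let $f(x,u)>0$ be definable. Then $\int_a^bf(x,u)\,du$ is comparable, uniformly in $(x,a,b)$, to a definable function with values in $[0,\infty]$.*

*Proof.* Let $(x,u)$ be nonstandard, and let $k$ be the definable closure of $x$. If $u\in k$, then $(x,u)$ lies in a standard definable set with finite fibers over $x$. Otherwise we find a standard definable $g$ with $g'\asymp f$ at $(x,u)$, where $g'=\partial_ug$. Compactness and cell decomposition then give the lemma.

So let $u\notin k$. Call the value at $(x,u)$ of a definable function *bounded* if it differs from an element of $k$ by a finite number. We claim that
$$\beta\ \text{bounded and}\ \lambda\ \text{unbounded}\quad\Longrightarrow\quad|\beta'|\ll|\lambda'| . \tag{6.1}$$
Otherwise $|\lambda'|\le C|\beta'|$ on a $k$-definable interval around $u$, on which $\beta$ is monotone with finite oscillation. Then $\lambda$ would be bounded.

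By the two results above, $f$ lies in a field $k_1\supset k$ that is closed under differentiation and whose orders of magnitude have finite rank modulo those of $k$. Hence there is a finite-dimensional real vector space $V$, spanned by logarithms of elements of $k_1$, with two properties. Its nonzero elements are unbounded, and every $\log|h|$ with $h\in k_1^\times$ lies in $V$ up to a bounded term.

If $V=0$, then $f\asymp c\in k$, and we take $g=cu$. Otherwise choose $0\ne\lambda\in V$ such that $\lambda'>0$ has the smallest possible order of magnitude. This is possible because $V$ has finite dimension. Note that $\lambda'\in k_1$, and put $\sigma=\log(f/\lambda')$.

If $\sigma$ is bounded, take $g=c\lambda$ with $c\in k$. If not, $\sigma$ differs from a nonzero element of $V$ by a bounded term. So (6.1) gives $|\sigma'|\gtrsim\lambda'$. Thus $\beta=\lambda'/\sigma'$ is finite, and $|\beta'|\ll\lambda'$ by (6.1) again. Now $g=e^\sigma\beta$ satisfies $g'=e^\sigma(\lambda'+\beta')\asymp f$. ∎

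If $\log f$ is Lipschitz in $x$ uniformly in $u$, then so is the logarithm of the integral when it is finite. A definable function within bounded distance of a Lipschitz function can be made Lipschitz by infimal convolution. This justifies the assertion in Section 2.1.

**Lemma 6.2.** *Let $W(\xi,u)$, $u\ge0$, be standard, definable and Lipschitz, and let $\xi_0$ be nonstandard. There are finitely many standard definable Lipschitz functions $u_j(\xi)\geq0$ such that on each interval into which the points $u_j(\xi_0)$ cut the half-line,*
$$|W(\xi_0,u)-c-\sigma u|\le u/8+O(1)$$
*for some constants $c$ and $\sigma$.*

*Proof.* The function $\varphi(u)=(W(\xi_0,u)-W(\xi_0,0))/u$ is bounded and piecewise monotone. So its total variation is finite.

Start with $b=\infty$ and $\sigma=\lim_{u\to\infty}\varphi(u)$. This limit does not depend on $\xi$. Put
$$b_1(\xi)=\sup_{0\le u\le b}\big(|W(\xi,u)-W(\xi,0)-\sigma u|-u/16\big).$$
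This is a standard definable Lipschitz function, and the required estimate holds for $16b_1\le u\le b$. If $b_1(\xi_0)$ is finite, we stop.

Otherwise there is $u^*\le b$ with $u^*\gtrsim b_1(\xi_0)$ and $|\varphi(u^*)-\sigma|>1/16$. Choose a standard $\delta>0$ with $\delta b_1(\xi_0)\le u^*$. Finitely many standard multiples of $b_1$ cut $[\delta b_1,16b_1]$ into intervals whose endpoints have ratio close to $1$. On these the estimate holds with $\sigma=0$, because $W$ is Lipschitz.

Now repeat the construction with $b=\delta b_1$ and with $\sigma$ equal to the standard part of $\varphi(b(\xi_0))$. Each repetition exhibits a variation of $\varphi$ of at least $1/17$ on the interval $[u^*,b]$, and these intervals do not overlap. So the process ends. ∎
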